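\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title{Quasisymmetric rigidity of $2$-step Carnot groups}
\author{Claude}
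\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that quasiconformal maps of a $2$-step Carnot group are biLipschitz unless the group is a Heisenberg group. This is the $2$-step case of a conjecture of Xie. We also give a criterion valid in every step, which applies to all non-abelian free Carnot groups on at least three generators.
\end{abstract}

\section{Introduction}

This paper determines the $2$-step Carnot groups on which every quasiconformal map is biLipschitz.

Let $N$ be a Carnot group with Lie algebra $\fn=V_1\oplus\cdots\oplus V_s$, and let $\Gamma$ be the group of graded automorphisms of $\fn$. A map $F$ is a \emph{$(K,C)$-quasi-similarity} if
\[
\tfrac CK\,d(x,y)\le d(F(x),F(y))\le CK\,d(x,y)\qquad\text{for all }x,y.
\]
Following \cite{X}, $N$ is \emph{quasisymmetrically rigid} if each $\eta$-quasisymmetric map $N\to N$ is a $(K,C)$-quasi-similarity with $K=K(\eta,N)$. We say that $N$ has \emph{property} (R) if, in addition, all quasiconformal homeomorphisms between open subsets of $N$ are locally biLipschitz.

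Euclidean spaces and Heisenberg groups \cite{B} carry quasiconformal maps that are not biLipschitz. Xie \cite{X} conjectured that no other Carnot group does. The local version of the conjecture is stated in \cite{KMX2}. Our main result proves both versions in step $2$.

\begin{theorem}\label{main1}
Every $2$-step Carnot group other than a Heisenberg group has property {\rm(R)}.
\end{theorem}

In arbitrary step we have a sufficient condition that does not refer to $\Gamma$.

\begin{theorem}\label{main2}
Let $s\ge2$. Suppose that $\fn=\fa\oplus\fb$ as a vector space, where $\fa$ and $\fb$ are graded subalgebras. Suppose that some non-zero $X\in\fa\cap V_1$ satisfies $[X,\fb]\subset\fb$ and
\[
V_s\not\subset \fa+[\fb,\fb]+(\ad X)^{s-1}(\fb\cap V_1).
\]
Then $N$ has property {\rm(R)}.
\end{theorem}

Xie \cite{X} proved quasisymmetric rigidity in step $2$ under the assumption that $\Gamma$ acts reducibly on $V_1$. Le Donne and Xie \cite{LX} extended this to all steps. Kleiner, M\"uller and Xie \cite{KMX2} proved the conjecture for groups that are non-rigid in the sense of Ottazzi and Warhurst \cite{OW}. They also treated products \cite{KMX1} and groups of unipotent triangular matrices \cite{KMX3}. The case where $\Gamma$ acts conformally goes back to Pansu \cite{P}; see \cite{CC,CO1}. For smooth maps of rigid groups the conjecture follows from \cite{CO2}. What remained in general were the rigid groups on which $\Gamma$ acts irreducibly but not conformally, for instance the free $2$-step group on three generators. Theorem \ref{main1} settles all such groups of step $2$. We do not prove the conjecture for all groups of step $s\ge 3$.

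The proof conjugates a small central translation by the given map $F$. Conjugation of translations is a standard tool for more regular contact maps \cite{OW,L,A}. For a quasiconformal map, however, the velocity of the resulting flow is not known to be integrable. We therefore project the displacement along the cosets of a subgroup and sum it, with signs, over the sheets of the projection. This is modelled on the trace construction for holomorphic chains \cite{HS}. By the approximation theorem of \cite{KMX1}, the sum solves a linear system exactly, and this forces it to be polynomial along certain horizontal lines. Being a polynomial of bounded degree is preserved under convergence in measure, so no integrability is needed in the limit.

Section \ref{prelim} lists the results that we use. Section \ref{tame} shows that control of the Jacobian along a single horizontal direction implies (R). Section \ref{split} obtains this control from complementary subalgebras and proves Theorem \ref{main2}. Theorem \ref{main1} is proved in Section \ref{two}, and Section \ref{ex} contains examples.

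\section{Preliminaries}\label{prelim}

\subsection{Carnot groups and forms}

Let $n=\dim N$ and $Q=\sum_j j\dim V_j$, and let $\delta_r$ denote the dilations. An inner product on $V_1$ determines the Carnot metric $d$. Property (R) does not depend on the inner product. We regard $\Gamma$ as a real algebraic subgroup of $GL(V_1)$. Elements of $\fn$ and of $\Lambda\fn^*$ are identified with left invariant vector fields and forms. For $X\in V_1$, an \emph{$X$-line} is a curve $t\mapsto g\exp tX$. A subscript $\C$ denotes complexification.

Elements of $V_j^*$ have \emph{weight} $j$, and weights add under wedge products. A form has weight $\ge w$ if it is a combination, with smooth coefficients, of left invariant forms of weight $\ge w$.

If $\fh$ is a graded subalgebra with annihilator $\fh^\perp\subset\fn^*$, a generator of $\Lambda^{\rm top}\fh^\perp$ is the pullback of an invariant volume form on $N/\exp\fh$. It is therefore closed and $\Ad(\exp\fh)$-invariant.

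\subsection{Quasisymmetric maps}\label{qs}

A homeomorphism $F$ is \emph{$\eta$-quasisymmetric}, where $\eta$ is a homeomorphism of $[0,\infty)$, if
\[
\frac{d(F(x),F(y))}{d(F(x),F(z))}\le\eta\Big(\frac{d(x,y)}{d(x,z)}\Big)
\]
for all distinct $x,y,z$. Quasiconformal maps between open subsets of $N$ are locally quasisymmetric, and quasiconformal maps of $N$ onto itself are quasisymmetric \cite{HK}.

Let $n\ge2$ and let $F:\Omega\to\Omega'$ be $\eta$-quasisymmetric, with $\Omega,\Omega'\subset N$ open. We use the following standard facts \cite{P,HK,KMX1}. The map $F$ lies in $W^{1,p}_{\rm loc}$ for some $p>Q$, and $F$ and $F^{-1}$ preserve null sets. At a.e.\ $x$ the maps $y\mapsto\delta_{1/r}(F(x)^{-1}F(x\,\delta_ry))$ converge locally uniformly, as $r\to0$, to the Pansu differential $dF(x)\in\Gamma$. The volume derivative of $F$ is $|\det dF|$. For $X\in V_1$, the map $F$ is locally absolutely continuous on a.e.\ $X$-line, with velocity $dF(X)$.

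Put $\ell_F=|\det dF|^{1/Q}$. By quasisymmetry, $\delta_{1/\ell_F}\circ dF$ lies in a compact subset of $\Gamma$ that depends only on $\eta$ and $N$. The constants implicit in $\lesssim$ and $\approx$ depend only on $\eta$ and on data fixed in $\fn$.

\subsection{Pansu pullback}

For a map $f$ with Pansu differential $df$, put $f_P^*\omega(x)=df(x)^*\omega(f(x))$.

\begin{theorem}[\cite{KMX1}]\label{approx}
Let $N'$ be a Carnot group and let $f\in W^{1,p}_{\rm loc}(\Omega,N')$, where $\Omega\subset N$ is open and $p>Q$.
\begin{itemize}
\item[\rm(a)] There are smooth maps $f_\rho$, defined on open sets exhausting $\Omega$, such that $f_\rho\to f$ locally uniformly as $\rho\to0$, and $f_\rho^*\omega\to f_P^*\omega$ in $L^1_{\rm loc}$ for every smooth $n$-form $\omega$ on $N'$ of weight $\ge Q$.
\item[\rm(b)] Let $\alpha$ and $\beta$ be closed left invariant forms on $N'$ and $N$ whose degrees add up to $n-1$ and whose weights add up to $Q-1$. Then $\int f_P^*\alpha\wedge d\psi\wedge\beta=0$ for all $\psi\in C_c^\infty(\Omega)$.
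\end{itemize}
\end{theorem}

\subsection{Two known cases}

The \emph{rank} of $Y\in\fn_\C$ is $\dim_\C[Y,\fn_\C]$. By \cite{OW}, $N$ is non-rigid exactly when $(V_1)_\C$ contains a non-zero element of rank at most one.

\begin{theorem}[\cite{KMX2}]\label{nonrigid}
If $(V_1)_\C$ contains a non-zero element of rank at most one, and $N$ is neither abelian nor a Heisenberg group, then $N$ has property {\rm(R)}.
\end{theorem}

\begin{theorem}[\cite{CC,CO1}]\label{conformal}
Let $s\ge2$, and suppose that $\Gamma$ acts on $V_1$ by similarities. Then quasiconformal maps between open subsets of $N$ are smooth, and those from $N$ onto $N$ are similarities. In particular $N$ has property {\rm(R)}.
\end{theorem}

\section{A tame direction implies biLipschitz}\label{tame}

In this section we reduce (R) to a one-sided estimate along the lines in one direction.

\begin{definition}
A unit vector $X\in V_1$ is \emph{tame} if for each $\eta$ there is a constant $C$ with the following property. Let $F:\Omega\to\Omega'$ be $\eta$-quasisymmetric. Then for a.e.\ $x\in\Omega$ and every $r$ with $B(x,2r)\subset\Omega$, there is an interval $I\subset[0,r]$ of length at least $r/C$ such that
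\[
\ell_F(x\exp tX)\le C\,\ell_F(x)\qquad\text{for a.e. }t\in I.
\]
\end{definition}

\begin{remark}\label{poly}
Suppose there are $m>0$ and $d$ such that, for every $F$ and every segment in $\Omega$ of a.e.\ $X$-line, we have $\ell_F^{-m}\approx|P|$ a.e.\ on the segment for some vector valued polynomial $P$ of degree at most $d$. Then $X$ is tame. Indeed, by Markov's inequality, $|P|\ge\frac12\max_{[0,r]}|P|\ge\frac12|P(0)|$ on a subinterval of $[0,r]$ of length $c(d)r$. In particular, $X$ is tame if $\ell_F$ is comparable to a constant on each such segment.
\end{remark}

\begin{proposition}\label{tameR}
If $V_1$ contains a tame vector, then $N$ has property {\rm(R)}.
\end{proposition}

\begin{proof}
Let $X$ be tame and let $F:\Omega\to\Omega'$ be $\eta$-quasisymmetric. Take $x$ as in the definition, on an $X$-line along which $F$ is absolutely continuous. Let $y\ne x$ and $r=d(x,y)$, with $B(x,2r)\subset\Omega$. Let $x',x''$ be the endpoints of $x\exp(IX)$. Integration along the line gives $d(F(x'),F(x''))\lesssim\ell_F(x)r$. Both $d(x',x)$ and $d(x',y)$ are at most $2C\,d(x',x'')$. Hence
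\[
d(F(x),F(y))\le2\eta(2C)\,d(F(x'),F(x''))\lesssim\ell_F(x)\,d(x,y).
\]
The same estimate holds for $F^{-1}$, and $\ell_{F^{-1}}(F(x))=1/\ell_F(x)$. So for a.e.\ $x$,
\begin{equation}\label{twosided}
d(F(x),F(y))\approx\ell_F(x)\,d(x,y)
\end{equation}
whenever $B(x,2d(x,y))\subset\Omega$ and $B(F(x),2d(F(x),F(y)))\subset\Omega'$.

These two conditions hold for all pairs if $\Omega=\Omega'=N$. In general they hold for all pairs in a small neighborhood of any given point. Exchanging $x$ and $y$ in \eqref{twosided} shows that $\ell_F$ is comparable to a constant on such a set. By \eqref{twosided} and continuity, $F$ is a $(K,C')$-quasi-similarity there, with $K=K(\eta,N)$.
\end{proof}

The reducible case is due to \cite{X,LX}, and a local version appears in \cite{KMX2}. We give a short proof in the form that we need.

\begin{lemma}\label{reducible}
If $0\ne W\subsetneq V_1$ is a $\Gamma$-invariant subspace, then every unit vector in $W$ is tame.
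\end{lemma}

\begin{proof}
Let $\fh$ be the subalgebra generated by $W$, and let $H=\exp\fh$. Let $X\in W$. By absolute continuity, $F$ maps the segments of a.e.\ $X$-line into cosets of $H$. By continuity this holds for every $X$-line, and the same is true of $F^{-1}$. Choose local coordinates $(u,h)\in N/H\times H$ in which Haar measure is $du\,dh$. Then $F(u,h)=(\bar F(u),F_u(h))$.

Each $F_u$ is a quasisymmetric map between open subsets of $H$. For a.e.\ $u$ it is absolutely continuous, with volume derivative $|\det(dF|_\fh)|$. This follows from Subsection \ref{qs} applied to $H$, or from absolute continuity on lines if $\dim H=1$. Pulling back Haar measure by $F$ and using Fubini's theorem, we get
\[
|\det dF|\,dh\,du=|\det(dF|_\fh)|\,dh\,\bar F^*(du).
\]
Thus $|\det(dF|_{\fn/\fh})|$ depends only on $u$. It is comparable to a positive power of $\ell_F$, so Remark \ref{poly} applies.
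\end{proof}

\section{Complementary subalgebras}\label{split}

In this section $s\ge2$, and we fix the following data:
\begin{itemize}
\item graded subalgebras $\fa,\fb$ with $\fn=\fa\oplus\fb$;
\item a non-zero subspace $L\subset\fa\cap V_1$ with $[L,\fb]\subset\fb$;
\item a non-zero linear map $\pi:V_s\to U$ that vanishes on $V_s\cap(\fa+[\fb,\fb])$.
\end{itemize}
Write $\fb_1=\fb\cap V_1$, and identify $\fb^*$ with $\fa^\perp$. Choose generators $\alpha$ of $\Lambda^{\rm top}\fb^\perp$ and $\beta$ of $\Lambda^{\rm top}\fa^\perp$ with $\alpha\wedge\beta=\vol$. For $T\in\Gamma$, define $\Delta(T)\in\R$ and $M(T)\in\operatorname{Hom}(L,\fb_1)$ by
\begin{equation}\label{minors}
T^*\alpha\wedge\beta=\Delta(T)\,\vol,\qquad
T^*(\mu\wedge\iota_X\alpha)\wedge\beta=\mu(M(T)X)\,\vol
\end{equation}
for $X\in L$ and $\mu\in\fb_1^*$. Let $\mathcal M$ be the linear span of the maps $M(T)$, $T\in\Gamma$.

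\begin{theorem}\label{trace}
Suppose that there are no $M\in\mathcal M_\C$, $\xi\in L_\C^*\setminus\{0\}$ and $Z\in U_\C\setminus\{0\}$ such that
\begin{equation}\label{char}
\pi\big(\ad X_s\cdots\ad X_2\,(MX_1)\big)=\xi(X_1)\cdots\xi(X_s)\,Z
\quad\text{for all }X_1,\dots,X_s\in L.
\end{equation}
Then every unit vector in $L$ is tame.
\end{theorem}

Theorem \ref{main2} follows. Take $L=\R X$, and choose $\pi$ so that it also vanishes on $(\ad X)^{s-1}\fb_1$. The left side of \eqref{char} is then zero, and Proposition \ref{tameR} applies.

We first record a version of the classical criterion for a system to be of finite type; compare \cite{OW}.

\begin{lemma}\label{finite}
Let $\fh$ be a finite dimensional, positively graded complex Lie algebra. Let $\mathcal P$ be a finitely generated graded module over its enveloping algebra $\mathcal U(\fh)$. If $\mathcal P/[\fh,\fh]\mathcal P$ is finite dimensional, then so is $\mathcal P$.
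\end{lemma}

\begin{proof}
We use induction on $\dim[\fh,\fh]$. If $[\fh,\fh]\neq0$, it contains a homogeneous central element $z\ne0$. By induction $\mathcal P/z\mathcal P$ is finite dimensional. Since $\mathcal P$ is graded, it is then finitely generated over $\C[z]$. On the finite dimensional $\fh$-module $\mathcal P/(z-1)\mathcal P$, the element $z\in[\fh,\fh]$ acts as the identity and has trace zero. This module is therefore zero. So $\mathcal P$ is a finitely generated torsion $\C[z]$-module, and hence is finite dimensional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trace}]
Let $F:\Omega\to\Omega'$ be $\eta$-quasisymmetric. Fix $Z_0\in V_s$, and put
\[
v(x)=dF(x)^{-1}Z_0,\qquad \varphi_t(x)=F^{-1}\big(\exp(tZ_0)F(x)\big).
\]
Fix open sets $\Omega_0\Subset\Omega_1\Subset\Omega$. For small $t>0$ the maps $\varphi_t$ are defined near $\overline{\Omega}_1$ and are uniformly quasisymmetric. They tend uniformly to the identity as $t\to0$.

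Multiplication $\exp\fa\times\exp\fb\to N$ is a diffeomorphism near the identity and commutes with dilations, so it is a global diffeomorphism. Hence there are smooth maps $a,b,q$ on $N\times N$ defined by
\[
x^{-1}y=ab,\qquad a\in\exp\fa,\quad b\in\exp\fb,\qquad q=xa=yb^{-1}.
\]
Let $q_t(x)$ and $b_t(x)$ be the values of $q$ and $b$ at $(x,\varphi_t(x))$, for $x\in\Omega_1$. Then $q_t$ tends uniformly to the identity.

The minors $\Delta(d\varphi_t)$ and $M(d\varphi_t)$ are $O(1+\ell_{\varphi_t}^Q)$, so they are bounded in $L^1(\Omega_1)$ uniformly in $t$. We can therefore define finite vector valued measures on $\Omega_0$ by
\[
\sigma=(q_t)_*\big(\overline{\log b_t}\;\Delta(d\varphi_t)\,dx\big),\qquad
m=(q_t)_*\big(M(d\varphi_t)\,dx\big).
\]
Here the bar denotes the class in $\fb/[\fb,\fb]$. Let $\sigma_j$ be the component of $\sigma$ of degree $j$, and put $w_t=\pi\sigma_s/t$.

\medskip\noindent\emph{Step 1. For small $t$ and all $X\in L$, the following hold on $\Omega_0$:}
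\begin{gather}
(q_t)_*\big(\Delta(d\varphi_t)\,dx\big)=dx,\label{degree}\\
X\sigma=-[X,\sigma]+mX\quad\text{in the sense of distributions}.\label{system}
\end{gather}

Regard $x,y,q,b$ as maps $N\times N\to N$, and write $\theta_g=g^{-1}dg$ for such a map $g$. Since $y=qb$, we have $\theta_y=\Ad(b^{-1})\theta_q+\theta_b$, where $\theta_b$ takes values in $\fb$. For $X\ne0$, the form $\iota_X\alpha$ generates the top exterior power of the annihilator of the subalgebra $\fb+\R X$. So $\alpha$ and $\iota_X\alpha$ are $\Ad(\exp\fb)$-invariant, and their contractions with $\fb$ vanish. It follows that $y^*\alpha=q^*\alpha$ and $y^*\iota_X\alpha=q^*\iota_X\alpha$. In the same way $x^*\beta=q^*\beta$. As $\iota_X\beta=0$, we obtain
\begin{equation}\label{qvol}
q^*\vol=y^*\alpha\wedge x^*\beta,\qquad q^*\iota_X\vol=y^*\iota_X\alpha\wedge x^*\beta .
\end{equation}

Let $\mu\in\fb^*$ be homogeneous and vanish on $[\fb,\fb]$. Then
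\[
d\big(\mu(\log b)\big)=\mu(\theta_b)=y^*\mu-\mu(\Ad(b^{-1})\theta_q),
\qquad \mu(\Ad(b^{-1})X)=\mu([X,\log b]).
\]
For $\psi\in C_c^\infty(\Omega_0)$ this gives
\begin{equation}\label{exact}
\begin{split}
d\big(\psi(q)\,\mu(\log b)\,q^*\iota_X\vol\big)
={}&\Big((X\psi)(q)\,\mu(\log b)-\psi(q)\,\mu([X,\log b])\Big)\,y^*\alpha\wedge x^*\beta\\
&+\psi(q)\,y^*(\mu\wedge\iota_X\alpha)\wedge x^*\beta .
\end{split}
\end{equation}
The form \eqref{exact} has weight $\ge Q$ on the Carnot group $N\times N$. By \eqref{qvol}, so does $q^*(\psi\,\vol)$.

Apply Theorem \ref{approx}(a) to $f=(\mathrm{id},\varphi_t)$. For small $t$ and $\rho$, the smooth map $q\circ f_\rho$ is uniformly close to the identity on $\overline\Omega_1$. It therefore has degree one over $\Omega_0$, and $\psi\circ q\circ f_\rho$ is supported in a fixed compact subset of $\Omega_1$. So the pullback of $q^*(\psi\,\vol)$ by $f_\rho$ has integral $\int\psi$. By Stokes' theorem, the pullback of \eqref{exact} has integral zero.

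Now let $\rho\to0$. The first identity becomes \eqref{degree}. The Pansu pullback of the last term in \eqref{exact} is $\psi(q_t)\,\mu(M(d\varphi_t)X)\,\vol$. If $\mu$ has weight $1$ this is \eqref{minors}, and otherwise both expressions vanish. So the second identity becomes \eqref{system}.

\medskip\noindent\emph{Step 2. There is $d$, depending only on the fixed data, such that $X^dw_t=0$ for all $X\in L$.}

By \eqref{system}, $X\sigma_j=-[X,\sigma_{j-1}]$ for $j\ge2$, and $X\sigma_1=mX$. Hence
\[
X_1\cdots X_s\,\pi\sigma_s=(-1)^{s-1}\pi\big(\ad X_s\cdots\ad X_2\,(mX_1)\big).
\]
Let $\mathcal R\subset L_\C^{\otimes s}\otimes U_\C^*$ be the annihilator of the tensors on the left side of \eqref{char}, as $M$ ranges over $\mathcal M_\C$. The elements of $\mathcal R$, viewed as differential operators, annihilate $w_t$. Let $\fh\subset\fn_\C$ be the subalgebra generated by $L_\C$, and set
\[
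\mathcal P=\big(\mathcal U(\fh)\otimes U^*_\C\big)/\,\mathcal U(\fh)\mathcal R .
\]
Then $\mathcal P/[\fh,\fh]\mathcal P$ is a finitely generated module over $\operatorname{Sym}(L_\C)$. The dual of its fiber at $\xi\in L^*_\C$ consists of those $Z\in U_\C$ for which $\mathcal R$ annihilates $\xi^{\otimes s}\otimes Z$. By hypothesis this fiber is zero for $\xi\ne0$. The module is therefore finite dimensional, by the Nullstellensatz. By Lemma \ref{finite}, $\mathcal P$ vanishes in some degree $d$. This gives $X^dw_t=0$.

\medskip\noindent\emph{Step 3. The density of the absolutely continuous part of $w_t$ converges in measure on $\Omega_0$ to $\pi v$.}

By Egorov's theorem there is a compact set $E\subset\Omega_0$, with $|\Omega_0\setminus E|$ as small as we like, with the following properties: $dF$ and $(dF)^{-1}$ are bounded on $E$, and the limits defining the Pansu differentials of $F$ on $E$ and of $F^{-1}$ on $F(E)$ are uniform. Since $Z_0$ is central, it follows that
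\begin{equation}\label{blowup}
\delta_{1/r}\big(x_0^{-1}\varphi_{\tau r^s}(x_0\,\delta_ry)\big)\longrightarrow y\exp(\tau v(x_0))\qquad(r\to0),
\end{equation}
uniformly for $x_0\in E$, $\tau\in[0,1]$ and $y$ in the closed unit ball.

Suppose that $x\in\Omega_1$ and $q_t(x)=x_0\in E$. Put $r=\max\{t^{1/s},d(x,x_0)\}$ and $\tau=t/r^s$. Then $r\to0$ uniformly as $t\to0$, and \eqref{blowup} gives
\[
\delta_{1/r}\big(x^{-1}\varphi_t(x)\big)=\exp(\tau v(x_0))+o(1).
\]
The factors of $x^{-1}\varphi_t(x)$ in $\exp\fa$ and $\exp\fb$ are $x^{-1}x_0$ and $b_t(x)$. Therefore
\[
\frac{d(x,x_0)}r\le C_E\,\tau^{1/s}+o(1),\qquad
\frac{\pi\big((\log b_t(x))_s\big)}{r^s}=\tau\,\pi v(x_0)+o(1).
\]
Either $\tau=1$ or $d(x,x_0)=r$, so the first relation bounds $\tau$ away from zero for small $t$. Dividing the second by $\tau$, we find
\[
t^{-1}\pi\big((\log b_t)_s\big)=\pi v\circ q_t+o(1)\quad\text{uniformly on }q_t^{-1}(E).
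\]
By \eqref{degree} and the $L^1$ bound on $\Delta(d\varphi_t)$, the total variation of $w_t-\pi v\,dx$ on $E$ tends to zero. This proves Step 3.

\medskip\noindent\emph{Conclusion.} Let $X\in L$ be a unit vector. Take $\Omega_0$ to be a flow box with coordinates $(u,\tau)$ in which $X=\partial_\tau$ and Haar measure is $du\,d\tau$. By Step 2, $w_t=\sum_{j<d}\nu_{j,t}(du)\,\tau^jd\tau$ for some measures $\nu_{j,t}$. So the density in Step 3 is a polynomial in $\tau$ of degree less than $d$, for a.e.\ $u$. Passing to an a.e.\ convergent sequence shows that $\pi v$ has the same property.

Polynomials on overlapping intervals agree. Letting $Z_0$ run through a basis of $V_s$, we conclude that $\pi\circ(dF)^{-1}|_{V_s}$ is a polynomial of degree less than $d$ on each segment in $\Omega$ of a.e.\ $X$-line. Its norm is comparable to $\ell_F^{-s}$. By Remark \ref{poly}, $X$ is tame.
\end{proof}

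\section{The $2$-step case}\label{two}

In this section we prove Theorem \ref{main1}. By Proposition \ref{tameR} and Theorem \ref{nonrigid}, we may make the following assumption.

\medskip\noindent
\textbf{For the rest of this section $\fn=V_1\oplus V_2$, no vector of $V_1$ is tame, and $(V_1)_\C$ has no non-zero element of rank at most one.}
\medskip

By Lemma \ref{reducible}, $\Gamma$ acts irreducibly on $V_1$, so $\Gamma$ is reductive. By \cite{M} we may choose the inner product on $V_1$ so that $\Gamma$ is closed under transposition. (We make this choice first, and understand the assumption above with respect to it.) Let $\fg$ be the Lie algebra of $\Gamma$, and let $\fp\subset\fg$ be the space of its traceless symmetric elements. Then
\[
\Gamma=\R_{>0}\cdot(\Gamma\cap O(V_1))\cdot\exp\fp .
\]
We shall show that $\fp=0$. Theorem \ref{main1} then follows from Theorem \ref{conformal}.

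\subsection{Constraints on the weights}

Let $\ft\subset\fp$ be a non-zero abelian subspace, and equip $\ft^*$ with the inner product given by the trace form. For $x,p\in\ft^*$, let $V^x\subset V_1$ be the weight space of weight $x$, and let $U^p\subset V_2$ be the weight space of weight $2p$. Thus
\[
[V^x,V^y]\subset U^{(x+y)/2}.
\]
Put $P_1=\{x:V^x\ne0\}$, $P_2=\{p:U^p\ne0\}$ and $\fn^y=V^y\oplus U^y$.

Let $p\in P_2$ and $x\in P_1\setminus\{p\}$. Call the pair $(p,x)$ \emph{admissible} if the open segment from $p$ to $x$ misses $P_1$, and one of the following holds:
\begin{itemize}
\item $p\notin P_1$;
\item $\dim U^p\le2$ and the open segment also misses $P_2$.
\end{itemize}
We write $x'=2p-x$.

\begin{lemma}\label{weights}
\mbox{}
\begin{itemize}
\item[\rm(a)] If $p\in P_1$, then $U^p=[V^p,V^p]$.
\item[\rm(b)] If $(p,x)$ is admissible, then $[X,V^{x'}]=U^p$ for every non-zero $X\in V^x$. In particular $x'\in P_1$.
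\item[\rm(c)] Let $p\in P_2\setminus P_1$, and let $x\in P_1$ be nearest to $p$. Then $\dim V^x=\dim V^{x'}$ and $\dim U^p\le2$. Moreover there are non-zero $\xi\in(V^x_\C)^*$, $Y\in V^{x'}_\C$ and $Z\in U^p_\C$ such that
\begin{equation}\label{rankone}
[X,Y]=\xi(X)Z\qquad\text{for all }X\in V^x_\C .
\end{equation}
For the splitting \eqref{halfspace} below and $L=V^x$, the map $X\mapsto\xi(X)Y$ is the $V^{x'}$-component of an element of $\mathcal M_\C$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Choose a linear function $H$ on $\ft^*$ that is injective on $P_1\cup P_2$. Write $U^p=[V^p,V^p]\oplus U'$, and set
\[
\fa=V^p\oplus[V^p,V^p]\oplus\bigoplus_{H(y)>H(p)}\fn^y,\qquad
\fb=U'\oplus\bigoplus_{H(y)<H(p)}\fn^y .
\]
These are subalgebras, and $[\fb,\fb]+[V^p,\fb]\subset\bigoplus_{H(y)<H(p)}U^y$. Suppose $U'\ne0$. Take $L=V^p$ and let $\pi$ be the projection onto $U'$. Then the left side of \eqref{char} vanishes, and Theorem \ref{trace} gives a tame vector. Hence $U'=0$.

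(b) Start with a linear function that is constant on the line through $p$ and $x$, and that does not take this value at any point of $P_1\cup P_2$ off the line. A small perturbation gives a linear function $H$ with these properties: $H$ is injective on $P_1\cup P_2$, $H(p)<H(x)$, and every $y\in P_1\cup P_2$ with $H(p)<H(y)<H(x)$ lies on the open segment.

If $p\notin P_1$, set
\begin{equation}\label{halfspace}
\fa=\bigoplus_{H(y)\ge H(x)}\fn^y,\qquad\fb=\bigoplus_{H(y)<H(x)}\fn^y .
\end{equation}
In this case all weights $y$ of $\fb_1$ satisfy $H(y)<H(p)$.

If $p\in P_1$, the bracket on $V^p$ is given by at most two alternating forms. By the classification of pairs of alternating forms \cite{S}, the underlying space is a direct sum of two subspaces that are isotropic for both. So $V^p=L_1\oplus L_2$ with $[L_1,L_1]=[L_2,L_2]=0$. Set
\[
\fa=L_1\oplus\bigoplus_{H(y)>H(p)}\fn^y,\qquad
\fb=L_2\oplus U^p\oplus\bigoplus_{H(y)<H(p)}\fn^y .
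\]
In this case no point of $P_2$ has its $H$-value strictly between $H(p)$ and $H(x)$.

In both cases $\fa$ and $\fb$ are subalgebras, $V^x\subset\fa$, $V^{x'}\subset\fb$ and $[V^x,\fb]\subset\fb$. The projection $\pi:V_2\to U^p$ vanishes on $V_2\cap(\fa+[\fb,\fb])$, and $\pi[X,\fb_1]=[X,V^{x'}]$ for $X\in V^x$. Suppose that $[X,V^{x'}]\neq U^p$ for a unit vector $X\in V^x$. Then Theorem \ref{trace}, applied to $L=\R X$ and $U=U^p/[X,V^{x'}]$, shows that $X$ is tame. This proves (b).

(c) The pair $(p,x)$ is admissible, so $x'\in P_1$. As $x'$ is also nearest to $p$, the pair $(p,x')$ is admissible too. By (b), for every non-zero $\lambda\in(U^p)^*$ the pairing $\lambda[\cdot,\cdot]$ between $V^x$ and $V^{x'}$ is non-degenerate. In particular the two spaces have the same dimension.

Apply Theorem \ref{trace} to \eqref{halfspace}, $L=V^x$ and $\pi$. Since no vector is tame, there are $M\in\mathcal M_\C$ and non-zero $\xi,Z$ such that the $V^{x'}$-component $M'$ of $M$ satisfies
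\[
[X_2,M'X_1]=\xi(X_1)\xi(X_2)Z.
\]
By non-degeneracy, $M'X=\xi(X)Y$ for some $Y\ne0$, and \eqref{rankone} holds. Let $Y_0$ be the real or imaginary part of $Y$, chosen to be non-zero. By (b), $U^p=[V^x,Y_0]$. By \eqref{rankone}, this space lies in the span of $\operatorname{Re}Z$ and $\operatorname{Im}Z$.
\end{proof}

\subsection{The center of $\fg$}

\begin{lemma}\label{center}
No non-zero element of $\fp$ is central in $\fg$.
\end{lemma}

\begin{proof}
Let $\fc$ be the space of central elements in $\fp$. Suppose that $\fc\ne0$, and take $\ft=\fc$. The group $\Gamma$ normalizes $\fc$ and acts on $\fc^*$ by isometries. By irreducibility it is transitive on $P_1$. So $P_1$ lies on a sphere about $0$, and all $V^x$ with $x\in P_1$ have the same dimension. Since $\fc$ is traceless, $P_1$ has barycenter $0$.

Suppose first that $\dim V^x=1$. Each $p\in P_2$ is then the midpoint of two distinct points of $P_1$, and lies inside the sphere. So $(p,x)$ is admissible for all $x\in P_1$. By Lemma \ref{weights}(b), $P_1$ is symmetric about $p$, and hence $p=0$. Thus $P_2=\{0\}$. For $X\in V^x$ we get $[X,\fn]=[X,V^{-x}]$, so $X$ has rank at most one. This is excluded.

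Suppose now that $\dim V^x\ge2$. We use forms in the manner of the product rigidity theorem of \cite{KMX1}. Each $x\in P_1$ is an extreme point of the convex hull of $P_1$. So $\fn^x$ is a subalgebra, and $\fk_x=\bigoplus_{y\ne x}\fn^y$ is a complementary ideal. Let $\alpha_x$ generate $\Lambda^{\rm top}(\fn^x)^\perp$. These closed forms have a common weight $w>0$, and $\Gamma$ permutes the lines they span. Hence, for quasisymmetric $F$,
\[
F_P^*\alpha_y=\sum_{z\in P_1}f_{yz}\,\alpha_z,\qquad\text{where }\sum_{y\in P_1}|f_{yz}|\approx\ell_F^{\,w}\text{ for each }z.
\]
Fix $x\in P_1$ and a unit vector $X\in V^x$. Let $\beta$ generate $\Lambda^{\rm top}(\fk_x+\R X)^\perp$. This form is closed and has degree $\dim\fn^x-1\ge1$. It therefore restricts to zero on $\fn^z\subset\fk_x$ for $z\ne x$. So $\alpha_z\wedge d\psi\wedge\beta=0$ for $z\ne x$, while $\alpha_x\wedge d\psi\wedge\beta$ is a non-zero constant times $(X\psi)\vol$.

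Theorem \ref{approx}(b) now gives $Xf_{yx}=0$ for all $y$. By Remark \ref{poly}, $X$ is tame. This is excluded as well.
\end{proof}

\subsection{The semisimple part of $\fg$}

Assume that $\fp\ne0$. Let $\fs$ be the sum of the non-compact simple ideals of $\fg$, and let $S\subset\Gamma$ be the corresponding connected normal subgroup. By Lemma \ref{center}, $\fp\subset\fs$. From now on $\ft$ is a maximal abelian subspace of $\fp$. We derive a contradiction in three lemmas.

We use the following facts about restricted roots \cite{K}. If $\gamma$ is a root, every non-zero $E$ in the root space $\fs_{-\gamma}$ belongs to an $\mathfrak{sl}_2$-triple whose semisimple element is the coroot $\gamma^\vee$. So the weights $z$ of a finite dimensional $\fs$-module are permuted by the Weyl group and satisfy $z(\gamma^\vee)\in\Z$. Moreover,
\begin{equation}\label{inj}
\text{each non-zero }E\in\fs_{-\gamma}\text{ is injective on the weight space of }z\text{ if }z(\gamma^\vee)>0 .
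\end{equation}
Maximal abelian subspaces of $\fp$ are conjugate under $S$, so $\Gamma=N_\Gamma(\ft)S$.

Since $V_1$ is $\Gamma$-irreducible, it is the sum of the $N_\Gamma(\ft)$-translates of one irreducible $\fs$-submodule. Two consequences follow.
\begin{itemize}
\item Every non-zero $\fs$-submodule of $V_1$ or $V_1^*$ has a non-zero weight.
\item If $0\in P_1$, then every such submodule also has the weight $0$, and $P_1$ lies in the root lattice.
\end{itemize}

\begin{lemma}\label{trivial}
$P_2\ne\{0\}$.
\end{lemma}

\begin{proof}
Suppose that $P_2=\{0\}$, so that $\fs$ acts trivially on $V_2$. If $0\notin P_1$, the vector $Y$ of Lemma \ref{weights}(c) has rank one, which is excluded. Hence $0\in P_1$.

Let $I$ be the space of $\fs$-invariant elements of $\Lambda^2V_1^*$. These are closed forms of weight $2$. The space $I$ contains $I_0=d(V_2^*)$, and both spaces are $\Gamma$-invariant.

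We claim that the wedge product $V_1^*\otimes I\to\Lambda^3V_1^*$ is injective. Let $(\omega_i)$ be a basis of $I$. The kernel is a submodule of a sum of copies of $V_1^*$. If it is non-zero, it contains a non-zero element $\sum\xi_i\otimes\omega_i$ in which all $\xi_i$ have the same weight $z\ne0$. Choose $X\in V^{-z}$ with some $\xi_i(X)\ne0$. Contracting $\sum\xi_i\wedge\omega_i=0$ with $X$ gives
\[
0\ne\omega:=\sum\xi_i(X)\,\omega_i=\sum\xi_i\wedge\iota_X\omega_i .
\]
Then $\{\iota_{X'}\omega:X'\in V_1\}$ is a non-zero submodule of $V_1^*$ whose weights lie in $\{z,-z\}$. It lacks the weight $0$, a contradiction. The claim follows.

\emph{Case 1: $I\ne I_0$.} Let $\omega_1,\dots,\omega_k$ be a basis of a complement of $I_0$ in $I$. For $F$ quasisymmetric and $\omega\in I$, write $F_P^*\omega\equiv\sum f_i\omega_i$ modulo $I_0$. Under the wedge pairing, the closed left invariant forms of degree $n-3$ and weight $Q-3$ are exactly the functionals on $\Lambda^3V_1^*$ that annihilate $d(V_1^*\wedge V_2^*)=V_1^*\wedge I_0$. Let $(X_j)$ and $(\theta_j)$ be dual bases of $V_1$ and $V_1^*$. Theorem \ref{approx}(b) gives
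\[
\sum_{i,j}\Big(\int f_i\,X_j\psi\Big)\,\theta_j\wedge\omega_i\in V_1^*\wedge I_0
\]
for every test function $\psi$. By the claim, $X_jf_i=0$ for all $i,j$. So the action of $dF$ on $I/I_0$ is locally constant. Its norm is comparable to $\ell_F^2$. Hence every unit vector is tame, a contradiction.

\emph{Case 2: $I=I_0$.} Let $D=\operatorname{End}_\fs(V_1)$. The invertible elements of $D$ preserve $I=I_0$, so they lie in $\Gamma$. Thus $D\subset\fg$. The algebra $D$ is closed under transposition. Its traceless symmetric elements lie in $\fs$ and commute with $\fs$, so they vanish. In particular $D$ contains no non-trivial orthogonal projection. So $V_1$ is $\fs$-irreducible, $D$ is a division algebra, and
\[
\dim V_2=\dim I\le\dim\operatorname{Hom}_\fs(V_1,V_1^*)\le\dim D .
\]
If $\dim V_2=1$, every vector has rank at most one. If $\dim V_2=2$, then $\lambda[\cdot,\cdot]$ is degenerate on $(V_1)_\C$ for some non-zero complex $\lambda$, and a vector in its kernel has rank at most one. Therefore $\dim V_2\ge3$, and $D$ is the algebra of quaternions. Transposition fixes only the scalars in $D$, so it is quaternionic conjugation. Hence $|hX|=|h|\,|X|$ for $h\in D$ and $X\in V_1$.

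Take a unit vector $X\in V^x$ with $x\ne0$. The subspace $DX\subset V^x$ is abelian, because $U^x=0$. The group $\Gamma$ normalizes $D$, and all automorphisms of $D$ are inner. So each $T\in\Gamma$ has the form $cT'$ with $c\in D$ and $T'$ $D$-linear. For a $D$-linear map $\kappa:V_1\to D$, the map
\[
h\longmapsto\kappa(T(hX))=c\,h\,\kappa(T'X)
\]
is thus zero or an orientation preserving similarity of $D\cong\R^4$.

Let $F:\Omega\to\Omega'$ be quasisymmetric, and let $F_1$ be the $V_1$-component of $\log F$. For a.e.\ $g\in\Omega$, the continuous map $u_\kappa(h)=\kappa(F_1(g\exp hX))$ lies in $W^{1,4}_{\rm loc}$, and its derivative is a.e.\ of the type just described. Suppose $B(g,2r)\subset\Omega$. By Liouville's theorem for $1$-quasiregular maps \cite{R}, on the ball $\{|h|<2r\}$ the map $u_\kappa$ is constant or is a M\"obius transformation without a pole there. So $|Du_\kappa|$ varies by a factor of at most $9$ on $\{|h|\le r\}$. Finally $\ell_F\approx\sum_\kappa|Du_\kappa|$, where $\kappa$ runs through a system of $D$-linear coordinates on $V_1$. Hence $X$ is tame, a contradiction.
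\end{proof}

\begin{lemma}\label{higher}
$\dim\ft=1$.
\end{lemma}

\begin{proof}
Suppose that $\dim\ft\ge2$. We first prove the following statement.

\smallskip\noindent
$(*)$ \emph{Let $p\in\ft^*$ and let $\gamma$ be a root with $p(\gamma^\vee)\ne0$. Then there is $x\in P_1$ with $2p-x\notin P_1$ such that the open segment from $p$ to $x$ misses both $P_1$ and the line $p+\R\gamma$.}
\smallskip

The set $P_1$ spans $\ft^*$ and has $0$ in its convex hull, so it is not contained in a line. Let $R$ be the set of points of $P_1$ at the least positive distance from $p+\R\gamma$. The reflection in $\gamma$ preserves $R$. So the barycenter of $R$ is orthogonal to $\gamma$, and differs from $p$. Hence some $x\in R$ has $2p-x\notin R$. As $2p-x$ and $x$ are equally far from the line, $2p-x\notin P_1$. The points of the open segment are at a smaller positive distance from the line. This proves $(*)$.

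By $(*)$ and Lemma \ref{weights}(b), we have $P_2\subset P_1\cup\{0\}$. By Lemma \ref{trivial}, $V_2$ has a non-zero weight. Let $z=2p$ be one of least norm; then $p\in P_1$. Let $\gamma$ be any root with $z(\gamma^\vee)>0$. Then $z(\gamma^\vee)=2p(\gamma^\vee)\ge2$, so $|z-\gamma|<|z|$. By \eqref{inj}, $z-\gamma$ is a weight of $V_2$. Therefore $z=\gamma$.

It follows that $z=\gamma$ is a root orthogonal to all roots other than $\pm\gamma$. So $p=\gamma/2$ is not in the root lattice, and hence $0\notin P_1$. By \eqref{inj} and Lemma \ref{weights}(c),
\[
0<\dim U^p\le\dim U^0\le2 .
\]
Take $x$ as in $(*)$. The open segment from $p$ to $x$ misses $P_1$ and the point $0\in p+\R\gamma$, so it misses $P_2$. Thus $(p,x)$ is admissible and $2p-x\notin P_1$. This contradicts Lemma \ref{weights}(b).
\end{proof}

\begin{lemma}\label{rank1}
$\dim\ft\ne1$.
\end{lemma}

\begin{proof}
Suppose that $\dim\ft=1$. Identify $\ft^*$ with $\R$ so that the roots are $\pm1$ and possibly $\pm2$. The weights of an irreducible $\fs$-module are symmetric about $0$ and congruent modulo $\Z$. So $P_1\subset\Z$ or $P_1\subset\frac12+\Z$. In both cases $V_2$ has integer weights. By Lemma \ref{trivial} and \eqref{inj} these include $1$ and $0$; that is, $U^{1/2}\ne0$ and $U^0\ne0$.

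Put $(p,x)=(0,\frac12)$ if $P_1\subset\frac12+\Z$, and $(p,x)=(\frac12,1)$ if $P_1\subset\Z$. Then $p\in P_2\setminus P_1$. By \eqref{inj}, $x\in P_1$, and $x$ is nearest to $p$. Also $x'=x-1$. Take $\xi,Y,Z$ as in Lemma \ref{weights}(c). The subalgebra $\fa$ of \eqref{halfspace} is $\bigoplus_{y\ge x}\fn^y$.

We claim that for each $T\in\Gamma$, the $V^{x'}$-component of $M(T)$ is the restriction to $V^x$ of an element of $\fs_{-1}$. The group $N_\Gamma(\ft)$ acts on $\ft$ by $\pm1$, so $\Gamma=S\,Z_\Gamma(\ft)$. Both $Z_\Gamma(\ft)$ and the positive root spaces preserve $\fa$. By the Bruhat decomposition, the elements
\[
T=\exp(E_1+E_2)\,T_0,\qquad E_j\in\fs_{-j},\quad T_0\in\Gamma,\quad T_0\fa=\fa,
\]
are dense in $\Gamma$. It suffices to consider these. Let $e\in\Lambda^{\rm top}\fa$ satisfy $\alpha(e)=1$, and write $T_0e=ce$. By \eqref{minors}, $\mu(M(T)X)=(\mu\wedge\iota_X\alpha)(Te)$. For $X\in V^x$ and $\mu\in(V^{x'})^*$, only the component of $Te$ whose $\ft$-weight is one less than that of $e$ contributes. That component is $cE_1e$. Hence $\mu(M(T)X)=c\,\mu(E_1X)$, which proves the claim.

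Consequently there is a non-zero $E\in(\fs_{-1})_\C$ with $EX=\xi(X)Y$ for all $X\in V^x_\C$.

Suppose $x=\frac12$. For $X_1,X_2\in V^x$, equation \eqref{rankone} gives
\[
E[X_1,X_2]=\xi(X_1)[Y,X_2]+\xi(X_2)[X_1,Y]=0 .
\]
By Lemma \ref{weights}(a), $\operatorname{Re}E$ and $\operatorname{Im}E$ annihilate $U^{1/2}$. This contradicts \eqref{inj}.

Suppose $x=1$. The maps $\operatorname{Re}E$ and $\operatorname{Im}E$ have rank at most $2$ on $V^1$. By \eqref{inj} and Lemma \ref{weights}(c), $\dim V^0=\dim V^1\le2$. By Lemma \ref{weights}(a), $[V^0,V^0]=U^0\ne0$. So $\dim V^1=2$ and $\dim U^0=1$. For non-zero $u\in U^{1/2}$, the map $E'\mapsto E'u$ from $\fs_{-1}$ to $U^0$ is injective by \eqref{inj}. Hence $\dim\fs_{-1}=1$, and $E$ is a complex multiple of a real root vector. Then $E$ has rank $2$ on $V^1_\C$, whereas $X\mapsto\xi(X)Y$ has rank $1$. This is a contradiction.
\end{proof}

Lemmas \ref{higher} and \ref{rank1} are incompatible, so $\fp=0$. This completes the proof of Theorem \ref{main1}.

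\section{Examples}\label{ex}

We give two applications of Theorem \ref{main2} in higher step, and one group that it does not reach. In all three examples $\Gamma$ acts irreducibly and non-conformally on $V_1$.

\medskip\noindent\textbf{First Example.}
Let $\fn$ be the free nilpotent Lie algebra of step $s\ge2$ on generators $X_1,\dots,X_m$, with $m\ge3$. Let $\fa$ be the subalgebra generated by $X_2,\dots,X_m$, let $\fb$ be the ideal generated by $X_1$, and let $X=X_2$. Grade $\fn$ by the degree in each generator. The element $(\ad X_3)^{s-1}X_1\in V_s$ has degree $1$ in $X_1$ and degree $0$ in $X_2$. This multidegree does not occur in $\fa$, in $[\fb,\fb]$, or in $\R(\ad X_2)^{s-1}X_1$. So $N$ has property (R).

\medskip\noindent\textbf{Second Example.}
Take a split real simple Lie algebra of type $D$ or $E$, with highest root $\theta$, and a simple root $\gamma$ orthogonal to $\theta$. Let $\fn$ be the nilradical of the maximal parabolic subalgebra defined by $\gamma$, graded by the coefficient of $\gamma$, and assume that $\fn$ is not abelian. The plane spanned by $\gamma$ and $\theta$ contains no roots other than $\pm\gamma$ and $\pm\theta$. So there is a linear function $H$ that vanishes on exactly these roots. Let $\fn_+$ and $\fn_-$ be the sums of the root spaces in $\fn$ on which $H$ is positive and negative, and let $X_\gamma,X_\theta$ be root vectors. Then
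\[
\fa=\fn_+\oplus\R X_\gamma,\qquad\fb=\fn_-\oplus\R X_\theta,\qquad X=X_\gamma
\]
satisfy $[\fb,\fb]+[X,\fb]\subset\fn_-$. So $N$ has property (R). In type $E_8$ this gives groups of each step from $2$ to $6$.

\medskip\noindent\textbf{Third Example.}
Let $\fn$ be the free nilpotent Lie algebra of step $3$ on two generators. Consider a splitting $\fn=\fa\oplus\fb$ with $\fb\ne0$ and a non-zero $X\in\fa\cap V_1$ normalizing $\fb$. Then $\fb$ is the ideal generated by a line $\R Y\subset V_1$, and $V_3\subset[\fb,\fb]+\R(\ad X)^2Y$. So Theorem \ref{main2} does not apply, and our results do not decide whether this group has property (R).

\end{document}
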